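\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{On the $L^{4}$-norm problem for typical eigenfunctions of polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be an arbitrary polygon and let $(u_j)$ be any orthonormal basis of Dirichlet or Neumann eigenfunctions of $P$, with frequencies $\lambda_j$. We prove that the root mean square of $\|u_j\|_4$ over $\lambda_j\leq\Lambda$ is $O(\log\Lambda)$. For almost all eigenfunctions this replaces the known bound $\lambda_j^{1/8}$ by $(\log\lambda_j)^{1+\varepsilon}$, with no hypothesis on the angles or on the billiard flow. If $P$ is rational, we show that the $L^p$-norms are bounded on average for every $p<4$.
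\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $M$ be a compact surface and let $(u_j)$ be an orthonormal basis of $L^2(M)$ with $-\Delta u_j=\lambda_j^2u_j$. We study a problem raised by Sogge and Zelditch \cite{SZ}: how large is $\|u_j\|_4$ for a typical index $j$? This norm detects whether $u_j$ has much of its mass on a set of small area, such as a thin tube around a geodesic. On a smooth closed surface one always has $\|u_j\|_4\ll(1+\lambda_j)^{1/8}$, by Sogge \cite{Sogge88}. For typical eigenfunctions, Sogge and Zelditch obtained a qualitative saving.

\begin{theorem*}
If the periodic geodesics of a smooth closed surface form a set of measure zero, then $\|u_j\|_4=o(\lambda_j^{1/8})$ along a subsequence of density one.
\end{theorem*}

\noindent Some hypothesis is needed, since Han \cite{Han} constructed a basis on the round sphere in which a positive proportion of the elements attain Sogge's bound. In negative curvature a power of $\log\lambda_j$ can be saved (\cite{HR}, \cite{BS}), and for Hecke--Maass forms a power of $\lambda_j$ (see \cite{HK}). On flat tori the $L^4$-norms are bounded, by Cooke \cite{Cooke} and Zygmund \cite{Zygmund}.

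\medskip
\noindent Here $M$ will be a polygon $P$, that is, a bounded connected plane domain whose boundary consists of finitely many disjoint simple closed polygonal curves. We impose Dirichlet or Neumann conditions. The theorem of Cooke and Zygmund covers the few polygons which unfold to a torus. In general, Blair, Ford and Marzuola \cite{BFM} showed that Sogge's exponent survives the diffraction at the vertices.

\begin{theorem*}
On every polygon, $\|u_j\|_4\ll_P(1+\lambda_j)^{1/8}$.
\end{theorem*}

\noindent It is also known that eigenfunctions keep some mass near the set of vertices \cite{HHM}, and that almost all of them equidistribute if $P$ is rational \cite{MR}. These results concern sets of fixed size and give no upper bounds for $L^4$-norms. We know of no smaller exponent for general polygons, even along a subsequence of density one. Our main result shows that the typical exponent is zero.

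\begin{theoremA}
Let $P$ be any polygon and let $(u_j)$ be any orthonormal basis of Dirichlet or of Neumann eigenfunctions. Then, for $\Lambda\geq2$,
\[
\sum_{\lambda_j\leq\Lambda}\|u_j\|_4^2\ll_P\Lambda^2(\log\Lambda)^2 .
\]
The same estimate holds on every flat cone surface.
\end{theoremA}

\noindent By Weyl's law the sum has $\asymp\Lambda^2$ terms, and each is at least $|P|^{-1/2}$. So the bound is optimal up to the logarithmic factor. By the inequalities of Chebyshev and H\"older, for every $\varepsilon>0$ there is a subsequence of density one along which
\[
\|u_j\|_4\leq(\log\lambda_j)^{1+\varepsilon},\qquad
\|u_j\|_1\geq(\log\lambda_j)^{-2-2\varepsilon},\qquad
\int_E|u_j|^2\leq|E|^{\frac12}(\log\lambda_j)^{2+2\varepsilon}
\]
for all measurable $E\subseteq P$.

\medskip
\noindent Recall that $P$ is \emph{rational} if the linear parts of the reflections in its sides generate a finite group. In this case the logarithm disappears below the exponent $4$.

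\begin{theoremB}
If $P$ is rational and $2\leq p<4$, then, for $\Lambda\geq2$,
\[
\sum_{\lambda_j\leq\Lambda}\|u_j\|_p^2\ll_{P,p}\Lambda^2
\qquad\text{and}\qquad
\sum_{\lambda_j\leq\Lambda}\|u_j\|_4^2\ll_{P}\Lambda^2\log\Lambda .
\]
\end{theoremB}

\noindent Nguyen and Grebenkov \cite{NG} asked whether high-frequency eigenfunctions can localize in a polygon. If a subsequence keeps a fixed fraction of its mass on sets whose areas tend to zero, then its $L^3$-norms tend to infinity. By Theorem B, in a rational polygon such a subsequence has density zero.

\medskip
\noindent Both theorems are statements about mean squares. They do not improve the bound for an individual eigenfunction, and they do not give a logarithmic bound for the mean of $\|u_j\|_4^4$, which is also considered in \cite{SZ}.

\subsection*{Sketch of proof}
Let $u$ have frequency $\lambda$ and put $r\approx\lambda^{-1/3}$. We decompose $u$ into wave packets of width $r$, whose directions are defined up to an angle $r^2$. Such a packet keeps its shape over a distance $1/r$. It then sweeps out an area of order one, so it typically meets only boundedly many vertices. The same scale occurs in the physical theory of superscars of Bogomolny and Schmit \cite{BoS}.

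\medskip
\noindent We first bound $\|u\|_4$ by a square function of the packets. As in the arguments of Zygmund, Fefferman \cite{Fefferman} and C\'ordoba \cite{Cordoba}, the reason is that four unit vectors with sum zero form two opposite pairs. Since no Fourier transform is available, we integrate by parts over the whole surface with discs of radius about $r$ removed around the vertices. The boundary terms have exactly the admissible size.

\medskip
\noindent The square function measures how tubes around geodesics overlap, as in Sogge's Kakeya--Nikodym estimates \cite{Sogge11}, except that our tubes are very long. Overlaps at a given angle are easy to count inside a thin rectangle which does not meet itself in a nearly parallel way. We show that a rectangle of area $A$ has this property for all positions outside a set of measure $O(A^{1/2})$, however long it is. This estimate takes the place of the non-divergence estimates for rational polygons \cite{KMS}, and its proof uses the commutator argument familiar from the Zassenhaus lemma. Finally, Bessel's inequality shows that on average the eigenfunctions have little mass on the exceptional set.

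\section{Background material and setup}

\subsection{Flat cone surfaces}

\begin{definition}
A \emph{flat cone surface} is a closed connected oriented surface $X$ with a finite non-empty subset $\Sigma$ and a flat metric on $X^\circ\coloneqq X\setminus\Sigma$, such that each point of $\Sigma$ has a neighbourhood isometric to the tip of a Euclidean cone. All positive cone angles are allowed, including $2\pi$. It is a \emph{translation surface} if parallel transport on $X^\circ$ is trivial.
\end{definition}

\noindent We use the Friedrichs Laplacian on $X$, whose form domain is $H^1(X)$. Two copies of a polygon glued along their sides form a flat cone surface, and finitely many reflected copies of a rational polygon form a translation surface (see \cite{BFM} and \cite{MT}). In both cases $\Sigma$ consists of the points coming from vertices. Odd or even reflection turns the Dirichlet or Neumann eigenfunctions into an orthogonal system of eigenfunctions on $X$. It is therefore enough to treat orthonormal systems on $X$.

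\medskip
\noindent From now on implied constants may depend on $X$, and $r>0$ is sufficiently small in terms of $X$. We let $(u_j)$ be a finite family of real eigenfunctions such that
\begin{equation}\label{eq:family}
r^{-3}\leq\lambda_j\leq r^{-3}+r^{-1}
\qquad\text{and}\qquad
\sum_j|\langle f,u_j\rangle|^2\leq\|f\|_2^2\quad\text{for all }f\in L^2(X).
\end{equation}
The real parts of an orthonormal system satisfy the second condition, and so do the imaginary parts. Also, $[\Lambda/2,\Lambda]$ is covered by $O(\Lambda^{2/3})$ intervals as in \eqref{eq:family}, with $r\asymp\Lambda^{-1/3}$. Hence Theorem A follows from
\begin{equation}\label{eq:goal}
\sum_j\|u_j\|_4^2\ll r^{-4}\log^2(1/r).
\end{equation}
We write $u$ for a member of the family and $\lambda$ for its frequency. A quantity attached to $u$ receives the index $j$ when $u=u_j$.

\subsection{Developing maps}

Let $SX$ be the unit tangent bundle of $X^\circ$, with Liouville measure $dz$ and fibres $S_xX$. We write $d(x)$ for the distance from $x$ to $\Sigma$, and we regard functions on $X$ as functions on $SX$. In the plane, $\tau_q$ is the translation by $q$, $k_\beta$ is the rotation by $\beta$, and
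\[
e_\beta\coloneqq(\cos\beta,\sin\beta),\qquad R(T,\delta)\coloneqq[-T,T]\times[-\delta,\delta].
\]

\noindent Given $z\in SX$, identify its tangent plane with $\mathbb R^2$ by the orientation-preserving isometry taking $z$ to $e_0$. Let $\iota_z$ be the exponential map in these coordinates. It is defined at those $q$ for which the corresponding geodesic segment avoids $\Sigma$, and it is a local isometry. A convex set $\Omega\ni0$ is \emph{free at $z$} if $\iota_z$ is defined on all of $\Omega$.

For a motion $g=\tau_qk_\beta$ with $q$ in the domain of $\iota_z$, put $zg\coloneqq(d\iota_z)_q(e_\beta)$. The map $z\mapsto zg$ is composed of fibre rotations and the geodesic flow, so it is injective and measure-preserving on its domain. If $\Omega$ is free at $z$ and $g(0)\in\Omega$, then $g^{-1}\Omega$ is free at $zg$, and $\iota_{zg}=\iota_z\circ g$ on this set.

\begin{definition}
Let $\Omega$ be free at $z$. A \emph{coincidence} in $\Omega$ is a pair of distinct points $q,q'\in\Omega$ with $\iota_z(q)=\iota_z(q')$. It determines a unique orientation-preserving motion $\psi$ with $\psi(q)=q'$ and $\iota_z\circ\psi=\iota_z$ near $q$. Its \emph{angle} is the absolute value of the rotation angle of $\psi$, taken in $[0,\pi]$.
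\end{definition}

\noindent By continuation along segments, the identity $\iota_z\circ\psi=\iota_z$ then holds near every point of the convex set $\Omega\cap\psi^{-1}\Omega$.

\begin{lemma}\label{lem:basic}
There is a constant $0<c_0<1/4$ such that the following statements hold.
\begin{enumerate}[(i)]
\item For a convex set $\Omega\ni0$, the set of $z$ at which $\Omega$ is not free has measure $O(|\Omega|)$.
\item Every coincidence $q,q'$ of angle at most $2c_0$ satisfies $|q-q'|\geq c_0$.
\item On a free disc of diameter less than $c_0$, the map $\iota_z$ is $O(1)$-to-one.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Omega$ is not free at $z$, there is $q\in\Omega$ such that the geodesic $s\mapsto\iota_z(sq)$ first reaches $\Sigma$ at $s=1$. We can recover $z$ from $q$, the cone point and the direction $\vartheta$ of arrival. In these coordinates $dz=dq\,d\vartheta$. So the measure in (i) is at most $|\Omega|$ times the sum of the cone angles.

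A coincidence gives a geodesic loop of length $|q-q'|$. If $c_0$ is small, every geodesic loop of length less than $c_0$ lies in the conical neighbourhood of a point of $\Sigma$, say of angle $\gamma$. On unrolling the cone, the loop becomes a segment which misses the apex. Thus $\psi$ is a rotation about the apex by $n\gamma$, where $n\in\mathbb Z$ and $0<|n\gamma|<\pi$. This proves (iii), and also (ii) once $2c_0$ is smaller than every cone angle.
\end{proof}

\subsection{Spectral clusters}

Near the cone points we rely on the following case of \cite[Theorem 2]{BFM}.

\begin{theorem}\label{thm:BFM}
For $\mu\geq0$, the spectral projector $\Pi_\mu$ of $\sqrt{-\Delta}$ on $X$ for the interval $[\mu,\mu+1]$ satisfies
\[
\|\Pi_\mu\|_{L^2\to L^4}\ll(1+\mu)^{\frac18},\qquad\|\Pi_\mu\|_{L^2\to L^\infty}\ll(1+\mu)^{\frac12}.
\]
\end{theorem}

\noindent We measure the mass of $u$ near $\Sigma$ by
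\[
V\coloneqq r^{-2}\int_{d\leq22r}u^2 .
\]

\begin{lemma}\label{lem:vertex}
We have $\|u\|_{L^4(d\leq21r)}^2\ll V$ and $\sum_jV_j\ll r^{-4}$.
\end{lemma}

\begin{proof}
We use the localization argument of Sogge \cite{Sogge16}. Let $\varphi\geq0$ be an even Schwartz function with $\varphi(0)=1$ and Fourier transform supported in $(-1,1)$. The operator
\[
Q\coloneqq\varphi\big(r(\sqrt{-\Delta}-\lambda)\big)+\varphi\big(r(\sqrt{-\Delta}+\lambda)\big)
\]
is a superposition of the operators $\cos(t\sqrt{-\Delta})$ with $|t|<r$, and $Qu=cu$ with $c\geq1$. By finite propagation speed, $Qu=Q(\mathbf 1_{d\leq22r}u)$ on $\{d\leq21r\}$. Splitting the spectrum into unit intervals and applying Theorem \ref{thm:BFM} and Cauchy--Schwarz, we get $\|Q\|^2_{L^2\to L^4}\ll r^{-1}\lambda^{1/4}\ll r^{-2}$. This proves the first claim.

The frequency interval in \eqref{eq:family} is covered by $O(1/r)$ unit intervals. So the $L^\infty$ bound of Theorem \ref{thm:BFM} and the second condition in \eqref{eq:family} give $\sum_ju_j(x)^2\ll r^{-4}$ for all $x$. The second claim follows, because $\{d\leq22r\}$ has area $O(r^2)$.
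\end{proof}

\subsection{Wave packets}

For a smooth function $\chi$ supported in the open unit disc and for $d(z)>r$, define
\[
W_\chi(z)\coloneqq\int_{\mathbb R^2}\chi(q)e^{-i\lambda rq_1}u(\iota_z(rq))\,dq .
\]
For a unit vector $e$, let $D_e$ be the generator of the flow $z\mapsto z\tau_{te}$. We write $D_1,D_2$ for the two coordinate directions. Integration by parts in $q$ gives
\[
(D_1-i\lambda)W_\chi=-r^{-1}W_{\partial_1\chi},\qquad D_2W_\chi=-r^{-1}W_{\partial_2\chi}.
\]
The eigenvalue equation gives $(D_1^2+D_2^2+\lambda^2)W_\chi=0$, which reads $2i\lambda rW_{\partial_1\chi}=W_{\Delta\chi}$. Therefore
\begin{equation}\label{eq:transport}
(D_1-i\lambda)W_\chi=\frac{i}{2\lambda r^2}W_{\Delta\chi},\qquad D_2W_\chi=-\frac1rW_{\partial_2\chi}.
\end{equation}
Since $\tau_{te}k_\beta=k_\beta\tau_{tk_{-\beta}e}$ and $\lambda r^2\geq1/r$, it follows that
\begin{equation}\label{eq:rotated}
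(D_e-i\lambda\,e\cdot e_\beta)\big[W_\chi(zk_\beta)\big]=c'\,W_{\Delta\chi}(zk_\beta)+c''\,W_{\partial_2\chi}(zk_\beta),
\end{equation}
where $c',c''$ are independent of $z$ and satisfy $|c'|\leq r$ and $|c''|\leq|e\wedge e_\beta|/r$.

\medskip
\noindent Fix a non-zero radial function $\chi_0\geq0$ as above. We write $W\coloneqq W_{\chi_0}$ and, for $0\leq n\leq9$,
\[
F_n(z)\coloneqq r^{-2}\sum_{|\alpha|\leq n}|W_{\partial^\alpha\chi_0}(z)|^2 .
\]
We set $F_n(z)=0$ if $d(z)\leq r$.

\begin{lemma}\label{lem:packets}
Let $d(x)>r$ and $z\in S_xX$.
\begin{enumerate}[(i)]
\item We have $u(x)=\kappa r^{-2}\int_{S_xX}W$, where $\kappa\asymp1$ depends only on $\lambda r$.
\item We have $\int_{S_xX}F_n\ll r^{-2}\int_{B(x,r)}u^2$.
\item We have $\sum_jF_{n,j}(z)\ll r^{-4}$.
\item Let $R=I\times[-r,r]$, where $I\ni0$ is a closed interval with $0<|I|\leq2/r$. If the closed $r$-neighbourhood of $R$ is free at $z$, then
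\[
F_6(z)\ll\frac1{|R|}\int_RF_9(z\tau_q)\,dq .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $v=u\circ\iota_z$. The mean of $v$ over the circle of radius $s\leq r$ is $J_0(\lambda s)u(x)$, where $J_0$ is the Bessel function. Hence
\[
\int_0^{2\pi}W(zk_\beta)\,d\beta=2\pi u(x)\int\chi_0(q)J_0(\lambda r|q|)^2\,dq .
\]
The last integral is $\asymp(\lambda r)^{-1}\asymp r^2$, which proves (i).

For (ii), note that $W_\chi(zk_\beta)$ is the integral of $v(rq)$ against $\chi(k_{-\beta}q)e^{-i\lambda re_\beta\cdot q}$. The inner product of two such test functions is $O_\chi((1+\lambda r|e_\beta-e_{\beta'}|)^{-2})$. Schur's test and Lemma \ref{lem:basic}(iii) give
\[
\int_0^{2\pi}|W_\chi(zk_\beta)|^2\,d\beta\ll_\chi r^2\int_{|q|\leq1}v(rq)^2\,dq\ll\int_{B(x,r)}u^2 .
\]

For (iii), write $\lambda_jr=r^{-2}+\epsilon_j$ with $0\leq\epsilon_j\leq1$ and expand $e^{-i\epsilon_jq_1}$ in a power series. This gives
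\[
W_{\chi,j}(z)=\sum_{m\geq0}\frac{(-i\epsilon_j)^m}{m!}\langle u_j,f_m\rangle,
\]
where the functions $f_m$ are independent of $j$. By Lemma \ref{lem:basic}(iii), $\|f_m\|_2\ll_\chi1/r$ uniformly in $m$. Minkowski's inequality and \eqref{eq:family} yield $\sum_j|W_{\chi,j}(z)|^2\ll_\chi r^{-2}$.

For (iv), let $f(q)=e^{-i\lambda q_1}W_\chi(z\tau_q)$. The one-dimensional Sobolev inequality in each variable gives
\[
|f(0)|^2\ll\frac1{|R|}\int_R\Big(|f|^2+|I|^2|\partial_1f|^2+r^2|\partial_2f|^2+|I|^2r^2|\partial_1\partial_2f|^2\Big),
\]
and the claim follows from \eqref{eq:transport}.
\end{proof}

\section{Proof of Theorem A}

\noindent Fix a smooth function $0\leq\rho\leq1$ on $X$ which vanishes for $d\leq20r$, equals $1$ for $d\geq21r$ and satisfies $|\nabla^m\rho|\ll r^{-m}$ for $m\leq2$. Let $\mathcal A\coloneqq\{20r\leq d\leq21r\}$. This set has area $O(r^2)$.

\subsection{Reduction to a square function}

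We begin with a quantitative statement about four unit vectors.

\begin{lemma}\label{lem:four}
Any four unit vectors in the plane can be numbered $\omega_1,\dots,\omega_4$ so that the following holds. Put
\[
\Xi\coloneqq\omega_1+\omega_2+\omega_3+\omega_4,\qquad a\coloneqq|\omega_1+\omega_2|,\qquad b\coloneqq|\omega_3+\omega_4|.
\]
Then $a\leq b$. If $b>0$, there are a unit vector $e$ and a number $s\gg b$ with
\[
|e\cdot\Xi|\gg bs\qquad\text{and}\qquad|e\wedge\omega_\nu|\ll s\quad(1\leq\nu\leq4).
\]
Moreover, either $s=1$, or both $|\omega_1+\omega_3|$ and $|\omega_2+\omega_4|$ lie in $[4b/5,3s]$.
\end{lemma}

\begin{proof}
Number the vectors so that $a$ is the smallest of the six numbers $|\omega_\mu+\omega_\nu|$, $\mu<\nu$. We have $b\leq a+|\Xi|$. If $|\Xi|>a/4$, then $b\leq5|\Xi|$, and we take $e=\Xi/|\Xi|$ and $s=1$.

Suppose that $|\Xi|\leq a/4$, so that $0<b\leq5a/4$. The identity $\sum_{\mu<\nu}|\omega_\mu+\omega_\nu|^2=8+|\Xi|^2$ gives $a\leq1.17$. Write
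\[
\omega_{1},\omega_2=\tfrac12(\omega_1+\omega_2)\pm he,\qquad\omega_{3},\omega_4=\tfrac12(\omega_3+\omega_4)\mp h'e',
\]
where $h=\sqrt{1-a^2/4}$, $h'=\sqrt{1-b^2/4}$, and the unit vectors $e$ and $e'$ are perpendicular to $\omega_1+\omega_2$ and $\omega_3+\omega_4$ respectively. After exchanging $\omega_3$ and $\omega_4$ if necessary, we have $e\cdot e'\geq0$. Then $s\coloneqq|e\wedge e'|\geq|e-e'|/\sqrt2$.

Since $h\geq4/5$, we have $0\leq h-h'\leq(b^2-a^2)/(4h)\leq a/4$. The vectors $\omega_1+\omega_3$ and $\omega_2+\omega_4$ are equal to $\Xi/2\pm(he-h'e')$. So if $c$ is the length of either of them, then
\[
a\leq c\leq\tfrac38a+|e-e'| .
\]
It follows that $4b/5\leq c\leq\frac85|e-e'|\leq3s$. Finally, $|e\cdot\Xi|=bs$ and $|e\wedge\omega_\nu|\leq b/2+s\ll s$.
\end{proof}

\noindent Let $G\subseteq SX$ be a measurable set which is invariant under $k_\pi$ and under all translations $\tau_q$. For Theorem A we only need $G=SX$; other choices will be used for Theorem B. Define
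\[
u_G(x)\coloneqq\kappa r^{-2}\int_{S_xX\cap G}W,\qquad S_G(x)\coloneqq\int_{S_xX\cap G}F_6 .
\]
The function $u_G$ is real, because $W(zk_\pi)=\overline{W(z)}$.

\begin{proposition}\label{prop:square}
We have
\[
\int_X\rho\,u_G^4\ll\int_X\rho\,S_G^2+r^{-2}\int_{\mathcal A}S_G^2 .
\]
\end{proposition}

\begin{proof}
For a quadruple of angles $\beta=(\beta_1,\dots,\beta_4)$ put
\[
J(\beta)\coloneqq\int_{SX}\rho(z)\prod_{\nu=1}^4(\mathbf 1_GW)(zk_{\beta_\nu})\,dz,
\qquad\text{so that}\qquad
\int_X\rho\,u_G^4=\frac{\kappa^4}{2\pi r^8}\int J(\beta)\,d\beta .
\]
As $J$ is symmetric, it suffices to integrate $|J|$ over the quadruples for which the vectors $\omega_\nu=e_{\beta_\nu}$ are numbered as in Lemma \ref{lem:four}.

Suppose that $b\geq r^2$, and integrate by parts along $D_e$. This vector field preserves $dz$ and the four indicator functions. By \eqref{eq:rotated}, the derivative of the product of the four packets equals $i\lambda\,e\cdot\Xi$ times that product, plus eight products of the same form. In each of these, one window $\chi$ is replaced by $\Delta\chi$ or $\partial_2\chi$, and the coefficient is a constant of size $O(r+s/r)=O(s/r)$. On the other hand, $\lambda|e\cdot\Xi|\gg bs/r^3$. So one integration by parts expresses $J$ through integrals of the same form with coefficients $O(r^2/b)$, and one integral containing $D_e\rho$ with coefficient $O(r^3/(bs))$.

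We repeat this twice more on the integrals which contain $\rho$, and estimate those which contain $D_e\rho$ trivially. With $f\coloneqq\mathbf 1_GF_6^{1/2}$, we obtain
\begin{equation}\label{eq:J}
|J(\beta)|\ll r^4\int_{SX}\big(K_1\rho+K_2\,r^{-2}\mathbf 1_{\mathcal A}\big)\prod_{\nu=1}^4f(zk_{\beta_\nu})\,dz,
\qquad K_1\coloneqq\Big(1+\frac b{r^2}\Big)^{-3},\quad K_2\coloneqq\frac{r^4}{bs}.
\end{equation}
For $0<b<r^2$ this bound is trivial, and $b=0$ occurs only on a null set.

Fix $\beta_1$ and $\beta_3$. Since $a\leq b$, the pairs $(\beta_2,\beta_4)$ with $b\leq t$ have measure $O(t^2)$. Hence $K_1$ has integral $O(r^4)$ over $(\beta_2,\beta_4)$, and so does the part of $K_2$ where $s=1$. On the remaining part, put $c=|\omega_1+\omega_3|$, which is fixed. There $b\ll c$ and $K_2\ll r^4/(bc)$, so the integral is again $O(r^4)$. The same bounds hold with the roles of $(\beta_1,\beta_3)$ and $(\beta_2,\beta_4)$ exchanged.

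Write $f_\nu=f(zk_{\beta_\nu})$ and insert $f_1f_2f_3f_4\leq f_1^2f_3^2+f_2^2f_4^2$ in \eqref{eq:J}. We get
\[
\int|J(\beta)|\,d\beta\ll r^8\int_X\big(\rho+r^{-2}\mathbf 1_{\mathcal A}\big)S_G^2,
\]
as required.
\end{proof}

\noindent Take $G=SX$ and write $S\coloneqq S_G$. By Lemma \ref{lem:packets}(i) and (ii), we have $u_G=u$ on the support of $\rho$ and $S\ll V$ on $\mathcal A$. Together with Lemma \ref{lem:vertex}, this gives
\begin{equation}\label{eq:reduction}
\|u\|_4^2\ll\|S\|_{L^2(d\geq20r)}+V .
\end{equation}

\subsection{Thin rectangles}

This subsection contains all the information about the geodesic flow that Theorem A requires.

\begin{definition}
Let $0<\delta\leq2T$. A vector $z\in SX$ is \emph{$(T,\delta)$-regular} if $R(T,\delta)$ is free at $z$ and contains no coincidence of angle at most $c_0\delta/T$.
\end{definition}

\begin{proposition}\label{prop:regular}
The vectors which are not $(T,\delta)$-regular form a set of measure $O((T\delta)^{1/2})$, uniformly in $T$ and $\delta$.
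\end{proposition}

\begin{proof}
We may assume that $T\delta$ is small. Then $\delta$ is small too, since $\delta^2\leq2T\delta$. By Lemma \ref{lem:basic}(i), we may discard the vectors at which $R(4T,4\delta)$ is not free.

Let $z$ be a remaining vector which is not regular. Take a coincidence $q,q'\in R(T,\delta)$ with $q_1\leq q_1'$ whose motion $\psi=\tau_vk_\alpha$ has $|\alpha|\leq c_0\delta/T$. Then $v=q'-k_\alpha q$ is within $\delta$ of $q'-q$. By Lemma \ref{lem:basic}(ii), we get $c_0/2\leq v_1\leq4T$ and $|v_2|\leq3\delta$. In particular $\psi(0)\in R(4T,4\delta)$, so the identity $\iota_z\circ\psi=\iota_z$ holds near $0$. This means that $z\psi=z$. Thus, for one of the numbers $t=2^mc_0/2\leq4T$ with $m\geq0$, the vector $z$ has the following property:
\begin{equation}\label{eq:return}
z\tau_vk_\alpha=z\quad\text{for some }v,\alpha\text{ with }t\leq v_1\leq2t,\quad|v_2|\leq3\delta,\quad|\alpha|\leq\delta/t .
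\end{equation}
By summing a geometric series, it is enough to show that for each such $t$ the vectors satisfying \eqref{eq:return} have measure $O(\eta)$, where $\eta\coloneqq(t\delta)^{1/2}$.

Put $w\coloneqq\eta/t$ and $Y\coloneqq R(100t,100w)$. Then $\delta/w=\eta$ and $w/t$ are small. We discard the vectors at which $Y$ is not free, which have measure $O(tw)=O(\eta)$. We claim that if $z$ and $zk_\beta$ are two remaining vectors satisfying \eqref{eq:return} and $|\beta|\leq w/t$, then
\begin{equation}\label{eq:gap}
|\beta|\leq7\delta/t .
\end{equation}
This will finish the proof. Indeed, each fibre of $SX$ is covered by $O(t/w)$ arcs of length $w/t$, so the remaining vectors occupy measure $O(\delta/w)=O(\eta)$ in it.

Let $(v,\alpha)$ and $(v'',\alpha')$ be the data in \eqref{eq:return} for $z$ and $zk_\beta$, and set $v'=k_\beta v''$. The motions $\psi=\tau_vk_\alpha$ and $\psi'=\tau_{v'}k_{\alpha'}$ satisfy $z\psi=z\psi'=z$. Therefore $\iota_z$ is invariant under $\psi$ on $Y\cap\psi^{-1}Y$, and likewise for $\psi'$. We have $v,v'\in R(3t,5w)$, so $\psi$, $\psi'$ and their inverses move every point of $Y$ by a vector in $R(4t,6w)$. Applying these four maps in succession, we see that $\iota_z$ is invariant near $0$ under the commutator $\psi\psi'\psi^{-1}\psi'^{-1}$. The commutator is the translation by
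\[
(1-k_{\alpha'})v-(1-k_\alpha)v',
\]
a vector of length $O(\delta)$. By Lemma \ref{lem:basic}(ii), this vector is zero. As $v,v'\neq0$, the angles $\alpha,\alpha'$ are either both non-zero or both zero.

In the first case, the formula $1-e^{i\alpha}=-2i\sin(\alpha/2)e^{i\alpha/2}$ shows that the lines $\mathbb Rv$ and $\mathbb Rv'$ make an angle $|\alpha-\alpha'|/2\leq\delta/t$. In the second case these lines are equal. For otherwise the parallelogram spanned by $v$ and $v'$ lies in the interior of $Y$, and $\iota_z$ induces a local isometry from the torus $\mathbb R^2/(\mathbb Zv+\mathbb Zv')$ to $X^\circ$. Its image is open and compact, which is impossible because $X^\circ$ is connected and not compact.

Finally, the arguments of $v$ and $v'$ are within $3\delta/t$ of $0$ and $\beta$ respectively. This proves \eqref{eq:gap}.
\end{proof}

\subsection{Estimation of the square function}

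We now decompose $S^2$ according to the angle between two packets and the size of the largest regular rectangle around them.

\begin{proposition}\label{prop:overlap}
There is a family of $O(\log^2(1/r))$ pairs $(A,E)$, depending only on $X$ and $r$, with $0<A\leq1$, $E\subseteq SX$ and $|E|\ll A^{1/2}$, such that
\[
\|S\|_{L^2(d\geq20r)}\ll\sum_{(A,E)}A^{-\frac12}\int_EF_9 .
\]
\end{proposition}

\begin{proof}
Let $\phi$ run through the numbers $1,\frac12,\frac14,\dots$ which are at least $r^2$. Let $I_\phi$ be the set of angles $\beta$ with $\phi/2<|\sin\beta|\leq\phi$, where the lower bound is omitted for the smallest $\phi$. Then
\begin{equation}\label{eq:angles}
\|S\|^2_{L^2(d\geq20r)}=\sum_\phi\int_{d(z)\geq20r}\int_{I_\phi}F_6(z)F_6(zk_\beta)\,d\beta\,dz .
\end{equation}
Fix $\phi$, and put
\[
\delta_\ell\coloneqq\ell\phi+r,\qquad A_\ell\coloneqq\ell\delta_\ell .
\]
Let $\ell$ run through the numbers $r,2r,4r,\dots$ with $A_\ell\leq1$. They satisfy $\ell\leq1/r$ and $\delta_\ell\leq2\ell$, and the largest of them has $A_\ell\geq1/4$. For $d(z)\geq20r$, let $\ell(z)$ be the largest such $\ell$ for which $z$ is $(4\ell,4\delta_\ell)$-regular. It exists, because $\ell=r$ qualifies by Lemma \ref{lem:basic}(ii).

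For the largest $\ell$ put $E_\ell=SX$. For the others, let $E_\ell$ be the set of vectors which are not $(16\ell,16\delta_\ell)$-regular. Proposition \ref{prop:regular} gives $|E_\ell|\ll A_\ell^{1/2}$. If $R(\ell,r)$ is free at $z$, then
\begin{equation}\label{eq:inE}
\ell(z)\leq\ell\ \text{ and }\ q\in R(\ell,r)\quad\Longrightarrow\quad z\tau_q\in E_\ell .
\end{equation}
Indeed, $\delta_{2\ell}\leq2\delta_\ell$. So if $z\tau_q$ were $(16\ell,16\delta_\ell)$-regular, then $z$ would be $(8\ell,4\delta_{2\ell})$-regular.

The substitution $(z,\beta)\mapsto(zk_\beta,-\beta)$ preserves the integral in \eqref{eq:angles}. So the contribution of $\phi$ is at most $2\sum_\ell\mathcal I_\ell$, where $\mathcal I_\ell$ is the part of the integral with $\ell(zk_\beta)\leq\ell(z)=\ell$. We will prove that
\begin{equation}\label{eq:piece}
\mathcal I_\ell\ll\frac1{A_\ell}\Big(\int_{E_\ell}F_9\Big)^2 .
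\end{equation}
Since there are $O(\log^2(1/r))$ pairs $(\phi,\ell)$, the proposition follows on taking square roots.

Write $\delta=\delta_\ell$, $R=R(\ell,r)$ and $H=\mathbf 1_{E_\ell}F_9$. For $\beta\in I_\phi$ we have $k_\beta R\subseteq R(2\ell,\delta)$. Thus the closed $r$-neighbourhoods of $R$ and $k_\beta R$ lie in $R(4\ell,4\delta)$, which is free at $z$. Lemma \ref{lem:packets}(iv) therefore applies at both $z$ and $zk_\beta$. With \eqref{eq:inE}, it gives
\[
F_6(z)F_6(zk_\beta)\ll(\ell r)^{-2}\int_R\int_RH(z\tau_q)H(zk_\beta\tau_{q'})\,dq\,dq'.
\]
We make the measure-preserving substitutions $\zeta=z\tau_q$ and $y=k_\beta q'-q$. Then $\zeta$ is $(3\ell,3\delta)$-regular, $y\in R(3\ell,3\delta)$, and $zk_\beta\tau_{q'}=\zeta\tau_yk_\beta$.

For fixed $y$ and $\beta$, the variable $q$ ranges over $R\cap(k_\beta R-y)$. This set has area at most
\[
\min\Big(4\ell r,\frac{4r^2}{|\sin\beta|}\Big)\ll\frac{\ell r^2}{\delta}.
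\]
For the smallest $\phi$, the last inequality holds because $\delta\leq3r$. Consequently
\[
\mathcal I_\ell\ll\frac1{\ell\delta}\int H(\zeta)\bigg(\int_{I_\phi}\int_{R(3\ell,3\delta)}H(\zeta\tau_yk_\beta)\,dy\,d\beta\bigg)d\zeta,
\]
where $\zeta$ runs over the $(3\ell,3\delta)$-regular vectors.

For such $\zeta$, the map $(y,\beta)\mapsto\zeta\tau_yk_\beta$ has Jacobian one. If two distinct points $(y,\beta)$ and $(y',\beta')$ have the same image, then $y,y'$ is a coincidence whose angle is the distance from $\beta$ to $\beta'$ on the circle. By regularity, this distance exceeds $c_0\delta/\ell\geq c_0\phi$. Since $I_\phi$ lies in two arcs of length $O(\phi)$, the map is $O(1)$-to-one. So the inner integral is $O(\int_{SX}H)$, which proves \eqref{eq:piece}.
\end{proof}

\subsection{Averaging over the spectrum}

The pairs $(A,E)$ are the same for all members of the family. Hence \eqref{eq:reduction}, Proposition \ref{prop:overlap}, Lemma \ref{lem:packets}(iii) and Lemma \ref{lem:vertex} give
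\[
\sum_j\|u_j\|_4^2\ll\sum_{(A,E)}A^{-\frac12}\int_E\sum_jF_{9,j}+\sum_jV_j
\ll r^{-4}\Big(1+\sum_{(A,E)}A^{-\frac12}|E|\Big)\ll r^{-4}\log^2(1/r).
\]
This is \eqref{eq:goal}, and Theorem A is proved. \qed

\section{Proof of Theorem B}

\noindent Now let $X$ be a translation surface. Then $SX=X^\circ\times\mathbb R/2\pi\mathbb Z$, and translations preserve the direction $\theta$. This allows us to treat each direction separately.

\subsection{Short saddle connections}

A \emph{saddle connection} is a geodesic segment with both endpoints in $\Sigma$ and with interior in $X^\circ$. We use Masur's upper bound \cite{Masur}.

\begin{theorem}\label{thm:Masur}
A translation surface has $O(L^2)$ saddle connections of length at most $L$.
\end{theorem}

\noindent The case where some cone angles equal $2\pi$ follows by passing to a finite cover branched over every point of $\Sigma$.

\medskip
\noindent Consider the saddle connections whose component perpendicular to $\theta$ has length at most $100r$. Let $L(\theta)$ be the minimum of their lengths and of $1/r$. Then $1\ll L(\theta)\leq1/r$. Thus the circle is partitioned into $O(\log(1/r))$ sets
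\[
\Theta_m\coloneqq\{\theta\mid2^{-m-1}<rL(\theta)\leq2^{-m}\},\qquad m\geq0,
\]
each invariant under $\theta\mapsto\theta+\pi$. A saddle connection of length $l$ has perpendicular component at most $100r$ for a set of directions of measure $O(r/l)$. Summing over $l\leq2^{-m}/r$ by means of Theorem \ref{thm:Masur}, we obtain
\begin{equation}\label{eq:theta}
|\Theta_m|\ll2^{-m}
\end{equation}
for $m\geq1$. For $m=0$ this is trivial.

\begin{lemma}\label{lem:pointwise}
If $d(x)\geq20r$ and $\theta\in\Theta_m$, then $F_6(x,\theta)\ll2^m\int_XF_9(x',\theta)\,dx'$.
\end{lemma}

\begin{proof}
Take $\theta$ to be horizontal and write $L=L(\theta)$. Let $X'$ be the translation surface obtained by dividing horizontal lengths by $L$ and vertical lengths by $100r$. By the definition of $L$, every saddle connection of $X'$ has length at least $1/2$. It follows that the open discs of radius $1/4$ about the cone points of $X'$ are disjoint embedded cones. Moreover, every closed geodesic of $X'$ has length at least $1/2$, since it lies in a cylinder bounded by saddle connections.

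Consider the rectangles $R^\pm=\pm[0,L/100]\times[-r,r]$. Their closed $r$-neighbourhoods lie in $\Omega^\pm=\pm[-r,L/100+r]\times[-2r,2r]$, which have diameter less than $1/20$ in the metric of $X'$. So at most one geodesic from $x$ can reach $\Sigma$ inside $\Omega^+\cup\Omega^-$, namely the radial one in a conical disc. In the original metric its endpoint is at distance at least $20r$ from the origin, and hence it lies outside $\Omega^+\cap\Omega^-=R(r,2r)$. Thus one of $\Omega^\pm$ is free at $(x,\theta)$.

This set contains no coincidence, since one would give a closed geodesic of $X'$ of length less than $1/20$. We conclude by applying Lemma \ref{lem:packets}(iv) to the corresponding rectangle $R^\pm$, which has area $\asymp rL\asymp2^{-m}$.
\end{proof}

\subsection{Interpolation}

Put $G_m\coloneqq X^\circ\times\Theta_m$ and $M_m\coloneqq\int_{G_m}F_9$. By Lemma \ref{lem:packets}(iii) and \eqref{eq:theta},
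\begin{equation}\label{eq:mass}
\sum_jM_{m,j}\ll2^{-m}r^{-4}.
\end{equation}
Lemma \ref{lem:pointwise} gives $S_{G_m}\ll2^mM_m$ on $\{d\geq20r\}$. Summing over $m$ and using \eqref{eq:reduction}, \eqref{eq:mass} and Lemma \ref{lem:vertex}, we obtain
\begin{equation}\label{eq:B4}
\sum_j\|u_j\|_4^2\ll r^{-4}\log(1/r).
\end{equation}

\noindent For $p<4$ we estimate the functions $u_{G_m}$ separately. Proposition \ref{prop:square} gives
\begin{equation}\label{eq:L4piece}
\|u_{G_m}\|^2_{L^4(\rho\,dx)}\ll2^mM_m .
\end{equation}
To bound the $L^2$-norm, we integrate by parts twice in the direction of $e_\theta-e_{\theta'}$. The coefficients $c',c''$ in \eqref{eq:rotated} are $O(1/r)$, and each derivative of $\rho$ also costs $O(1/r)$. Therefore
\[
\Big|\int_X\rho(x)W(x,\theta)\overline{W(x,\theta')}\,dx\Big|\ll r^2\Big(1+\frac{|e_\theta-e_{\theta'}|}{r^2}\Big)^{-2}\int_X\big(F_4(x,\theta)+F_4(x,\theta')\big)\,dx .
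\]
Integrating over $\theta,\theta'\in\Theta_m$, we find
\begin{equation}\label{eq:L2piece}
\|u_{G_m}\|^2_{L^2(\rho\,dx)}\ll M_m .
\end{equation}

\noindent Let $\sigma\coloneqq2-4/p\in[0,1)$. H\"older's inequality between \eqref{eq:L4piece} and \eqref{eq:L2piece} gives $\|u_{G_m}\|^2_{L^p(\rho\,dx)}\ll2^{\sigma m}M_m$. On the support of $\rho$ we have $u=\sum_mu_{G_m}$, and Lemma \ref{lem:vertex} takes care of the region $d\leq21r$. By Minkowski's inequality and \eqref{eq:mass},
\begin{equation}\label{eq:Bp}
\Big(\sum_j\|u_j\|_p^2\Big)^{\frac12}\ll r^{-2}\Big(1+\sum_{m\geq0}2^{(\sigma-1)m/2}\Big)\ll_pr^{-2}.
\end{equation}
Summing \eqref{eq:B4} and the square of \eqref{eq:Bp} over the frequency intervals in \eqref{eq:family} proves Theorem B. \qed

\end{document}
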